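\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\norm}[1]{\|#1\|}

\title{The doubly parabolic Keller--Segel system as a scaling limit of particles, for every sensitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brownian particles which emit a diffusing chemical and drift along its gradient are shown to converge to the doubly parabolic Keller--Segel system. The result holds for every sensitivity, on every time interval where the limit density is bounded. In dimension two no regularization is needed. In dimension $d\ge3$ the radius of emission may be as small as a constant times $(\log N/N)^{1/(d-2)}$. The error is at most $N^{-1/d+o(1)}$ plus a multiple of this radius.
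\end{abstract}

\section{Introduction}

The Keller--Segel system \cite{KS} is the basic model of chemotaxis. It couples the density $\rho$ of a population of cells with the concentration $c$ of a chemical which the cells produce and follow. In its doubly parabolic form, on $\RR^d$, it reads
\begin{equation}\label{KS}\tag{$KS$}
\begin{cases}
\partial_t\rho=\Delta\rho-\chi\dv(\rho\nabla c),\\
\theta\,\partial_tc=\Delta c-\lambda c+\rho ,
\end{cases}
\end{equation}
where $\theta>0$, $\lambda\ge0$, and $\rho$ has mass one. The parameter $\chi$ is the sensitivity. In the plane, under suitable assumptions on the data, solutions are global if $\chi<8\pi$ \cite{CC,Miz}, and also for larger $\chi$ if $\theta$ is large \cite{BGK}. In general they may blow up; see for instance \cite{Wi}.

The density $\rho$ is meant to replace a large number of individual cells. Our aim is to justify this replacement for as long as $\rho$ stays bounded. The microscopic model is
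\begin{equation}\label{PS}\tag{$PS$}
\begin{cases}
dX^i_t=\chi\nabla c^i_t(X^i_t)\,dt+\sqrt2\,dB^i_t,\\
\theta\,\partial_tc^i=\Delta c^i-\lambda c^i+\frac1N\sum_{j\ne i}\Phi_{\eps^2}(\cdot-X^j_t),\qquad c^i_0=c_0,
\end{cases}
\end{equation}
for $i=1,\dots,N$. Here $\Phi_{\eps^2}$ is the heat kernel at time $\eps^2$, so each cell emits within a radius of order $\eps$. The value $\eps=0$ corresponds to point sources. A cell does not react to its own emission.

For $\theta=0$ the particles form a Markov process with pair interaction, and much is known; see \cite{FJ,BJW,Ta} and their references. For $\theta>0$ each particle feels the whole past of the others. Stevens \cite{St} derived chemotaxis equations from a moderately interacting system in which the chemical also consists of particles, and a two-species system in the plane is studied in \cite{FT2}. A fixed regularization is considered in \cite{BF,LM}, and a logarithmically vanishing one in \cite{CWY}. Point sources were treated in dimension one by Jabir, Talay and Toma\v sevi\'c \cite{JTT}.

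The closest work is that of Fournier and Toma\v sevi\'c \cite{FT}, on point sources in the plane. For $\chi$ below an explicit threshold they construct the particle system, prove tightness, and show that every limit point solves a nonlinear martingale problem associated with \eqref{KS}. This leaves open the approximation for larger $\chi$, and the convergence of the whole sequence.

We settle both questions for bounded initial densities, with a rate. We also treat every $d\ge3$, down to radii far below the typical distance $N^{-1/d}$ between particles. For small $\chi$, the paper \cite{FT} allows more singular data and gives almost sure global existence for each $N$; we do not recover these two features.

The strategy comes from the work of Flandoli, Leocata and Ricci \cite{FLR} on particles in a viscous fluid. They truncate the coupling by means of a uniform norm and estimate the mollified empirical measure of the truncated system. They then prove uniform convergence to a limit which stays below the threshold, and conclude that the truncation can be removed.

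\subsection{Difficulties}

\subsubsection{A critical drift with memory}
In the plane the interaction has the same scaling as the diffusion. The a priori estimate of \cite{FT} bounds the close encounters between a particle and the past of another one by the drift, and then the drift by the close encounters. This loop closes only if $\chi$ is small.

Our Theorem \ref{teo:local} is a localized version of the first half of the loop, in any dimension and with exponentially small failure probability. Its test functions are adapted from \cite{FT,FJ}, and its weight satisfies $|\nabla w|\le w$, like the mollifier of \cite{FLR}. For the second half we use the splitting argument of Hedberg \cite{He}. It yields a constant which is small when the \emph{local} mass is small, whatever $\chi$ is. That small local mass can replace small total mass is a familiar principle in the regularity theory of \eqref{KS}.

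\subsubsection{The regularized empirical measure}
The local mass has to be controlled at all small scales. We mollify the empirical measure, in the tradition of Oelschl\"ager \cite{Oe}, at the scale $\delta\sim(\log N/N)^{1/d}$. This scale is unrelated to $\eps$. It is just large enough for the mollified density to be bounded. It is also so small that a bounded density leaves only $O(\log N)$ particles in each ball of radius $\delta$, which is all we need to know at smaller scales. We estimate the mollified density through its mild formulation, as is done for moderate interactions in \cite{ORT}.

\subsubsection{The truncation and its removal}
We stop the system when the mollified density exceeds the supremum of $\rho$ by one. To show that this does not happen, we must bound in the uniform norm the flux caused by interactions at distances below $\delta$. For this reason the estimate on close encounters is needed in all parabolic cylinders simultaneously. In \cite{FLR} the removal rests on path-by-path uniqueness, which is not available for point sources. Stopping the system, rather than modifying its coefficients, makes uniqueness unnecessary.

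\medskip
Section \ref{sec:main} contains the notation and the main result, Theorem \ref{teo:main}. Section \ref{sec:prel} introduces the truncated system and its elementary bounds. Section \ref{sec:local} proves the estimate on close encounters. Section \ref{sec:trunc} shows convergence of the truncated system, and Section \ref{sec:full} removes the truncation.

\section{Notation and Main Results}\label{sec:main}

We write $\Phi_v(x)=(4\pi v)^{-d/2}e^{-|x|^2/4v}$ and $P_vf=\Phi_v*f$. Solving the equation for the chemical leads to
\[
b^0_t=\chi e^{-\lambda t/\theta}P_{t/\theta}\nabla c_0,\qquad
\Gamma^\eps_u(x)=\frac\chi\theta e^{-\lambda u/\theta}\nabla\Phi_{u/\theta+\eps^2}(x).
\]
The kernel satisfies
\begin{equation}\label{eq:kernel}
|\Gamma^\eps_u(x)|\le C(\eps^2+u+|x|^2)^{-(d+1)/2}.
\end{equation}

\subsection{Definition of solutions}

\begin{defi}
A \emph{bounded solution} of \eqref{KS} on $[0,T]$ is a measurable family of probability densities with $\sup_{t\le T}\norm{\rho_t}_\infty<\infty$ and
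\begin{equation}\label{eq:mild}
\rho_t=P_t\rho_0-\int_0^t\dv P_{t-s}(b_s\rho_s)\,ds,\qquad
b_t=b^0_t+\int_0^t\Gamma^0_u*\rho_{t-u}\,du .
\end{equation}
\end{defi}

Thus $b=\chi\nabla c$. For the data considered below, the usual Picard iteration gives a unique bounded solution on every $[0,T]$ with $T<T^*$. Here $T^*$ is infinite, or is the time at which $\norm{\rho_t}_\infty$ blows up.

\begin{defi}\label{def:PS}
Let $p\in(1,2)$. Consider a filtered probability space, satisfying the usual conditions, with independent Brownian motions $B^i$ and independent $\mathcal F_0$-measurable points $X^i_0$ of law $\rho_0$. A \emph{solution of class $p$} of \eqref{PS} consists of a stopping time $\zeta$ and continuous adapted processes such that, for $t\le\zeta$,
\begin{align*}
X^i_t&=X^i_0+\int_0^t\beta^i_s\,ds+\sqrt2\,B^i_t,\\
\beta^i_t&=b^0_t(X^i_t)+\frac1N\sum_{j\ne i}\int_0^t\Gamma^\eps_{t-s}(X^i_t-X^j_s)\,ds .
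\end{align*}
We require that, almost surely, the last integral converges absolutely for a.e.\ $t\le\zeta$, and $\int_0^{\zeta\wedge T}|\beta^i_t|^p\,dt<\infty$.
\end{defi}

For $\eps>0$ the drift is a bounded Lipschitz functional of the paths on $[0,T]$. There is then a unique solution with $\zeta=T$, and it is of every class $p$.

We compare the particles with the independent processes
\begin{equation}\label{eq:nonlinear}
d\bar X^i_t=b_t(\bar X^i_t)\,dt+\sqrt2\,dB^i_t,\qquad \bar X^i_0=X^i_0 .
\end{equation}

\subsection{The empirical measure of the particle system}
For a constant $A\ge1$, to be chosen, set
\[
\mu_t=\frac1N\sum_{i=1}^N\delta_{X^i_t},\qquad
\delta=\Big(\frac{A\log N}N\Big)^{1/d},\qquad
\rho^N_t=P_{\delta^2}\mu_t .
\]
The error and its mollification are denoted by
\[
h_t=\mu_t-\rho_t,\qquad g_t=P_{\delta^2}h_t .
\]
For $0\le a<1$ we use the norm
\[
\norm f_{-a}=\sup_{0<v\le1}v^{a/2}\norm{P_vf}_\infty .
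\]
When $a=0$ and $f$ is bounded and continuous, this is $\norm f_\infty$.

\subsection{Main Result}\label{sec:hyp}
Our hypotheses are the following.
\begin{enumerate}
\item $d\ge2$, $\chi\in\RR$, $\theta>0$, $\lambda\ge0$, and $\nabla c_0$ is bounded and Lipschitz.
\item $\rho_0$ is a bounded probability density with finite first moment.
\item $\rho$ is a bounded solution of \eqref{KS} on $[0,T]$.
\item $1<p<2$ and $0<a<p-1$.
\end{enumerate}

\begin{teo}\label{teo:main}
Under these hypotheses there are positive constants $A,C_*,C,\eps_0,N_0$ with the following properties. Let $N\ge N_0$ and $0\le\eps\le\eps_0$. If $d\ge3$, assume also that
\begin{equation}\label{eq:scaling}
N\eps^{d-2}\ge C_*\log N .
\end{equation}
Put $e_N=(\log N/N)^{a/d}+\eps$.

\emph{(i)} For every solution of class $p$ of \eqref{PS}, with probability at least $1-C/N$, we have
\begin{gather}
\sup_{t\le\zeta\wedge T}\norm{\rho^N_t}_\infty\le\sup_{t\le T}\norm{\rho_t}_\infty+1,\qquad
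\frac1N\sum_i\int_0^{\zeta\wedge T}|\beta^i_t|^p\,dt\le C,\label{eq:main1}\\
\frac1N\sum_i\ \sup_{t\le\zeta\wedge T}|X^i_t-\bar X^i_t|\le Ce_N,\label{eq:main2}
\end{gather}
and, simultaneously for all Lipschitz functions $\varphi$ with compact support,
\begin{equation}\label{eq:main3}
\sup_{t\le\zeta\wedge T}|\langle\mu_t-\rho_t,\varphi\rangle|\le Ce_N\big(\norm\varphi_{W^{1,1}}+\norm{\nabla\varphi}_\infty\big).
\end{equation}

\emph{(ii)} If $d=2$ and $\eps=0$, there is a solution of class $p$ with $\PP(\zeta\ge T)\ge1-C/N$.
\end{teo}

\begin{cor}\label{cor:chaos}
Let $\eps_N\to0$, subject to \eqref{eq:scaling} if $d\ge3$. When $\eps_N=0$, take any solutions of class $p$ with $\PP(\zeta\ge T)\to1$. Then the empirical measure of the trajectories $X^i_{\cdot\wedge\zeta}$ converges in probability to the law of $\bar X^1$ on $C([0,T];\RR^d)$. If $\eps_N>0$, any fixed number of trajectories converge in law to independent copies of $\bar X^1$.
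\end{cor}

\begin{oss}
Since $p$ may be close to $2$, any $a<1$ can be reached. The exponent $1/d$ in \eqref{eq:main3} cannot be improved. To see this, take for $\varphi$ the distance to $\{X^1_t,\dots,X^N_t\}$, truncated at $1$ and multiplied by a fixed cut-off equal to $1$ on a large ball. Then $\langle\mu_t,\varphi\rangle=0$, while $\langle\rho_t,\varphi\rangle\ge cN^{-1/d}$ because $\rho_t$ is bounded.
\end{oss}

\begin{oss}
For $d\ge3$, a particle at rest builds a potential well of depth of order $1/(N\eps^{d-2})$. Up to the logarithm, \eqref{eq:scaling} says that this well cannot trap another particle. We do not prove that such a condition is necessary. Nor do we claim uniqueness for \eqref{PS} when $\eps=0$; part (i) applies to all solutions.
\end{oss}

\section{Preliminary results}\label{sec:prel}

Besides $A$ we use a small parameter $\eta\in(0,1)$. Both are fixed in Section \ref{sec:full}. From now on $C$ and $c$ may depend on the data of Section \ref{sec:hyp}, but not on $A,\eta,N,\eps$. Constants $C'$, and the meaning of ``$N$ large'', may also depend on $A$ and $\eta$.

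We use the singular Gronwall lemma: if $G\ge0$ is bounded and measurable, and $G(t)\le m+C\int_0^t(t-s)^{-1/2}G(s)\,ds$ on a subinterval of $[0,T]$ starting at $0$, then $G\le Cm$ there. It follows from the classical lemma after one iteration.

\begin{lem}\label{lem:limit}
The fields $b_t$ and $b_t-b^0_t$ are bounded and Lipschitz, uniformly in $t\le T$. The solution of \eqref{eq:nonlinear} has law $\rho_t$ at time $t$, and $\int|x|\rho_t\,dx\le C$.
\end{lem}
\begin{proof}
The bound $\norm{\nabla P_vf}_\infty\le Cv^{-1/2}\norm f_\infty$ shows that $b$ is bounded. Then \eqref{eq:mild} gives $[\rho_t]_{C^{1/2}}\le Ct^{-1/4}$. Since $\norm{\nabla^2P_vf}_\infty\le Cv^{-3/4}[f]_{C^{1/2}}$,
\[
\norm{\nabla(b_t-b^0_t)}_\infty\le C\int_0^tu^{-3/4}(t-u)^{-1/4}\,du\le C .
\]
By It\^o's formula the law of $\bar X^i_t$ solves the first equation in \eqref{eq:mild}, with the same $b$. The singular Gronwall lemma in total variation shows that it equals $\rho_t$. The moment bound follows because $b$ is bounded.
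\end{proof}

\begin{lem}\label{lem:heat}
Let $0\le a<1$, let $f$ be bounded and continuous, and let $\varphi$ be bounded and Lipschitz. For $v>0$ in a bounded range,
\[
\norm{P_vf}_\infty+v^{1/2}\norm{\nabla P_vf}_\infty\le Cv^{-a/2}\norm f_{-a}.
\]
Moreover $\norm{\varphi f}_{-a}\le C\norm\varphi_{W^{1,\infty}}\norm f_{-a}$.
\end{lem}
\begin{proof}
The first bound follows from the definition and $\nabla P_v=\nabla P_{v/2}P_{v/2}$. Differentiating $P_{v-u}(\varphi P_uf)$ in $u$ gives
\[
P_v(\varphi f)-\varphi P_vf=\int_0^vP_{v-u}\big[\dv(\nabla\varphi\,P_uf)+\nabla\varphi\cdot\nabla P_uf\big]\,du .
\]
The integrand is at most $C\norm{\nabla\varphi}_\infty\big((v-u)^{-1/2}+u^{-1/2}\big)u^{-a/2}\norm f_{-a}$. Its integral is bounded for $v\le1$, since $a<1$.
\end{proof}

\subsection{The truncated system}
Set
\[
R=\sup_{t\le T}\norm{\rho_t}_\infty+1,\qquad r_0=\sqrt\eta,\qquad K=(5d+5)\log N,
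\]
and
\[
\eps_*=0\quad(d=2),\qquad \eps_*=(\delta^d/\eta)^{1/(d-2)}\quad(d\ge3).
\]
We assume $\eps_*\le\eps\le1$. For $d\ge3$ the lower bound is \eqref{eq:scaling} with $C_*=A/\eta$. We take $N$ so large that $\delta\le r_0/4$; then $\eps_*\le\delta$.

Fix a solution of class $p$. The \emph{truncated system} is this solution stopped at
\[
\tau=\zeta\wedge T\wedge\inf\Big\{t:\ \norm{\rho^N_t}_\infty\ge R\ \text{ or }\ \max_i|X^i_t|\ge N^2\Big\}.
\]
Both quantities in the braces are continuous in $t$.

Let $w(x)=\exp(-\sqrt{1+|x|^2})$. Then $w\le1$, $|\nabla w|\le w$, $|\Delta w|\le Cw$, and
\begin{equation}\label{eq:gauss}
(1+|x|/r)\,\Phi_{r^2}(x)+r|\nabla\Phi_{r^2}(x)|\le Cr^{-d}w(x/r).
\end{equation}

\begin{lem}\label{lem:mass}
On $\{\tau>0\}$, for all $t\le\tau$ and $x\in\RR^d$,
\begin{align}
\mu_t(B(x,r))+\int w\Big(\frac{y-x}r\Big)\mu_t(dy)&\le Cr^d&&\text{if }r\ge\delta,\label{eq:mass1}\\
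\mu_t(B(x,r))&\le C\eta\,r^{d-2}&&\text{if }\eps_*\le r\le r_0,\ r>0.\label{eq:mass2}
\end{align}
\end{lem}
\begin{proof}
Since $\Phi_{\delta^2}\ge c\delta^{-d}$ on $B(0,\delta)$, we have $\mu_t(B(x,\delta))\le CR\delta^d$. Covering by balls gives \eqref{eq:mass1}. For \eqref{eq:mass2}, use $r^d\le\eta r^{d-2}$ when $\delta\le r\le r_0$, and $\delta^d\le\eta r^{d-2}$ when $\eps_*\le r\le\delta$.
\end{proof}

We measure the distance from particle $i$ to the past of particle $j$ by
\[
\ell^{ij}(t,s)=\big(\eps_*^2+t-s+|X^i_t-X^j_s|^2\big)^{1/2}.
\]
Define a measure on $(0,\infty)$ by
\[
\nu^i_t(U)=\frac1N\sum_{j\ne i}\int_0^t\one_U(\ell^{ij}(t,s))\,ds ,
\]
and put
\[
I^i_t=\int_{(0,\delta]}\ell^{-d-1}\,\nu^i_t(d\ell),\qquad
D^i_t(r)=\int_{(0,r]}\ell^{-d-p}\,\nu^i_t(d\ell).
\]

\begin{lem}\label{lem:drift}
On $\{\tau>0\}$, for $t\le\tau$ and $\delta\le r\le r_0$,
\begin{equation}\label{eq:hedberg}
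I^i_t\le\delta^{p-1}D^i_t(r),\qquad I^i_t\le C\eta^{1-1/p}D^i_t(r)^{1/p},\qquad |\beta^i_t|\le C+CI^i_t .
\end{equation}
\end{lem}
\begin{proof}
The first inequality is immediate. Next, $\nu^i_t((0,\varrho])$ is at most $\varrho^2\sup_{s\le t}\mu_s(B(X^i_t,\varrho))$, and it vanishes for $\varrho<\eps_*$. Hence it is at most $C\eta\varrho^d$ for $\varrho\le r_0$, and at most $C\varrho^{d+2}$ for $\varrho\ge\delta$.

Split the integral defining $I^i_t$ at any $\varrho>0$, and sum the upper part over dyadic intervals. This gives
\[
I^i_t\le\varrho^{p-1}D^i_t(r)+C\eta/\varrho .
\]
Optimizing in $\varrho$ proves the second inequality.

Finally, \eqref{eq:kernel} and $\eps\ge\eps_*$ give $|\beta^i_t|\le C+C\int\ell^{-d-1}d\nu^i_t$. A dyadic interval at scale $\varrho\in[\delta,1]$ contributes at most $C\varrho$. The region $\ell>1$ contributes at most $CT$.
\end{proof}

\section{A local estimate on close encounters}\label{sec:local}

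The next result does not use the form of the drift, so we state it separately. Its constants depend only on $d$ and $p$.

\begin{teo}\label{teo:local}
Let $m>0$, $\kappa\in[0,1]$, and let $\sigma$ be a bounded stopping time. Suppose that $dY^i=\alpha^i\,dt+\sqrt2\,dB^i$ on $[0,\sigma]$, with $\alpha^i$ progressively measurable and $\int_0^\sigma|\alpha^i|^pdt<\infty$. Assume that, on $\{\sigma>0\}$,
\begin{equation}\label{eq:morrey}
m\,\#\{j:|Y^j_t-x|\le\varrho\}\le\varrho^{d-2}
\end{equation}
for all $t\le\sigma$, $x\in\RR^d$ and $\varrho\in[\kappa,1]$, $\varrho>0$. Define
\[
\mathcal D^i_t=m\sum_{j\ne i}\int_0^t
\frac{\one\{t-s+|Y^i_t-Y^j_s|^2\le4\}}{(\kappa^2+t-s+|Y^i_t-Y^j_s|^2)^{(d+p)/2}}\,ds .
\]
Let $W$ be the constant $1$ or a translate of $w$, and put $W_i=W(Y^i_t)$. Fix $t_0\ge0$ and $K>0$, and let $J=[t_0,t_0+1]\cap[0,\sigma]$. Then, with probability at least $1-e^{-K}$,
\begin{equation}\label{eq:local}
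\int_J\sum_iW_i\mathcal D^i_t\,dt\le C\Big(\sup_J\sum_iW_i+\int_J\sum_iW_i|\alpha^i_t|^p\,dt+K\Big).
\end{equation}
\end{teo}

\begin{proof}
We assume $\kappa>0$ until the last step.

\emph{Step 1: test functions.} Write $\ell(u,x)=(\kappa^2+u+|x|^2)^{1/2}$, and let $\one(u,x)$ be the indicator of $\{u+|x|^2\le4\}$. Choose a smooth $\vartheta$, with values in $[0,1]$, which is supported in this set and equals $1$ for $u+|x|^2\le1$. Let $q=d+p-2$, so that $q>0$ and $q\ne2$. Define
\[
F(u,x)=\vartheta(u,x)\big(\kappa^2+u+|x|^2/8\big)^{-q/2},\qquad
\psi(x)=\frac{\vartheta(0,x)}{q-2}\,(\kappa^2+|x|^2)^{1-q/2}.
\]
Where $u+|x|^2<1$, direct differentiation gives
\begin{align*}
(\partial_u+\Delta)F&\le-q\Big(\frac12-\frac p8\Big)\big(\kappa^2+u+|x|^2/8\big)^{-q/2-1},\\
\Delta\psi&=-\big(d\kappa^2+(2-p)|x|^2\big)(\kappa^2+|x|^2)^{-q/2-1}.
\end{align*}
Elsewhere the derivatives are bounded uniformly in $\kappa$. Therefore
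\begin{equation}\label{eq:test}
\begin{aligned}
(\partial_u+\Delta)F&\le(C-c\ell^{-q-2})\one,& |F|&\le C\ell^{-q}\one,& |\nabla F|&\le C\ell^{-q-1}\one,\\
\Delta\psi&\le(C-c\ell^{-q})\one,& |\psi|&\le C\ell^{2-q}\one,& |\nabla\psi|&\le C\ell^{1-q}\one,
\end{aligned}
\end{equation}
where $u=0$ in the second line. Fix $\Lambda$ so large that
\begin{equation}\label{eq:Lambda}
F(0,\cdot)+2\Lambda\Delta\psi\le(C-c\ell^{-q})\one .
\end{equation}

\emph{Step 2: consequences of \eqref{eq:morrey}.} Define a measure $\pi^i_t$ on $(0,3]$ by
\begin{multline*}
\int f\,d\pi^i_t=m\sum_{j\ne i}\int_0^t\big(f(\ell)\one\big)(t-s,Y^i_t-Y^j_s)\,ds\\
+m\sum_{j\ne i}\big(\ell^2f(\ell)\one\big)(0,Y^i_t-Y^j_t).
\end{multline*}
By covering, \eqref{eq:morrey} holds up to a constant for $\varrho\in[\kappa,3]$. Since $\ell\ge\kappa$, it follows that $\pi^i_t((0,\varrho])\le C\varrho^d$ for all $\varrho>0$. Also $\int(1+\ell^{-2})$ against the second part of $\pi^i_t$, and the total mass of the first part, are bounded by $C$. Set
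\[
Q^i=\int\ell^{-d-p}\,d\pi^i_t\ \ge\ \mathcal D^i_t,\qquad H^i=\int\ell^{1-d-p}\,d\pi^i_t .
\]
Dyadic summation gives $\int\ell^{2-d-p}d\pi^i_t\le C$, because $p<2$. It also gives $H^i\le\varrho Q^i+C\varrho^{1-p}$ for every $\varrho>0$, because $p>1$. Hence
\begin{equation}\label{eq:H}
H^i\le C(Q^i)^{1-1/p},\qquad (H^i)^2\le C(1+Q^i).
\end{equation}

\emph{Step 3: It\^o's formula.} Let
\[
U^i_t=m\sum_{j\ne i}\Big[\int_0^tF(t-s,Y^i_t-Y^j_s)\,ds+\Lambda\psi(Y^i_t-Y^j_t)\Big],\qquad
L_t=\sum_iW_iU^i_t .
\]
By \eqref{eq:test} and Step 2, $|U^i_t|\le C$. Apply It\^o's formula to $t\mapsto F(t-s,Y^i_t-Y^j_s)$ for fixed $s$, and integrate in $s$. This is allowed because $F$ is smooth with compact support. Apart from the terms containing the $dY^k$, the differential of $U^i$ is
\[
m\sum_{j\ne i}\Big[\int_0^t(\partial_u+\Delta)F(t-s,Y^i_t-Y^j_s)\,ds+\big(F(0,\cdot)+2\Lambda\Delta\psi\big)(Y^i_t-Y^j_t)\Big]dt .
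\]
By \eqref{eq:test}, \eqref{eq:Lambda} and Step 2, this is at most $(C-cQ^i)\,dt$.

In $dL$, the term containing $\Delta W$ and the covariation of $W_i$ with $U^i$ add at most $CW_i(1+H^i)\,dt$. Thus
\[
dL\le\sum_iW_i(C+CH^i-cQ^i)\,dt+\sum_i\Xi^i\cdot(\alpha^i\,dt+\sqrt2\,dB^i),
\]
where
\begin{multline*}
\Xi^i=\nabla W(Y^i_t)U^i_t
+mW_i\sum_{j\ne i}\Big[\int_0^t\nabla F(t-s,Y^i_t-Y^j_s)\,ds+\Lambda\nabla\psi(Y^i_t-Y^j_t)\Big]\\
-m\Lambda\sum_{j\ne i}W_j\nabla\psi(Y^j_t-Y^i_t).
\end{multline*}
In the last sum only indices with $|Y^j_t-Y^i_t|\le2$ contribute, and for these $W_j\le CW_i$. Therefore $|\Xi^i|\le CW_i(1+H^i)$. By \eqref{eq:H} and Young's inequality,
\[
dL\le\sum_iW_i\big(C+C|\alpha^i|^p-cQ^i\big)\,dt+dM,\qquad
d\langle M\rangle\le C\sum_iW_i(1+Q^i)\,dt,
\]
where $M$ is the martingale part on $J$. We used $W\le1$ in the second bound.

For $\gamma>0$, the process $\exp(2\gamma M-2\gamma^2\langle M\rangle)$ is a supermartingale. So, with probability at least $1-e^{-K}$, we have $M\le\gamma\langle M\rangle+K/(2\gamma)$ at all times. Choose $\gamma$ so small that the terms $Q^i$ in $\gamma\langle M\rangle$ are absorbed. Integrating over $J$ and using $|L|\le C\sum_iW_i$ gives \eqref{eq:local}.

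\emph{Step 4: the case $\kappa=0$.} The hypothesis then holds for every positive $\kappa$. As $\kappa\downarrow0$, the left side of \eqref{eq:local} increases to its value at $\kappa=0$, while the right side does not change. The exceptional events therefore increase, and their union has probability at most $e^{-K}$.
\end{proof}

\section{Scaling limit for the truncated system}\label{sec:trunc}

\subsection{A priori estimates}

The following proposition is the step at which smallness of $\eta$ replaces smallness of $\chi$.

\begin{prop}\label{prop:apriori}
Let $\eta$ be small enough and $N$ large. On an event $\Omega_1$ of probability at least $1-C'/N$,
\begin{equation}\label{eq:global}
\frac1N\sum_i\int_0^\tau D^i_t(r_0)\,dt\le C',
\end{equation}
and
\begin{equation}\label{eq:flux}
\frac1N\sum_i\int_Jw\Big(\frac{X^i_t-x}r\Big)I^i_t\,dt\le Cr^{d+1}\min\big\{(\delta/r)^{p-1},\eta^{1-1/p}\big\}
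\end{equation}
for all $r\in[\delta,r_0]$, $|x|\le3N^2$, and all intervals $J\subset[0,\tau]$ of length at most $r^2$.
\end{prop}
\begin{proof}
Take $r=2^{-k}r_0\ge\delta$ with $k\ge0$ an integer. Apply Theorem \ref{teo:local} to
\[
Y^i_t=r^{-1}X^i_{r^2t},\quad \alpha^i_t=r\beta^i_{r^2t},\quad m=N^{-1}r^{2-d},\quad \kappa=\eps_*/r,\quad\sigma=\tau/r^2 .
\]
For small $\eta$, \eqref{eq:morrey} follows from \eqref{eq:mass2}. Moreover $\mathcal D^i_t\ge r^pD^i_{r^2t}(r)$.

We use all intervals $J=[nr^2,(n+1)r^2]\cap[0,\tau]$ with integer $0\le n\le T/r^2$. As weights we use $W_i=1$, and $W_i=w((X^i_t-x_0)/r)$ with $x_0\in r\mathbb Z^d$, $|x_0|\le4N^2$. There are at most $CN^{2d+3}$ choices in all. By the choice of $K$, with probability at least $1-C'/N$ all of them satisfy
\[
r^{p-2}\int_J\sum_iW_iD^i_t(r)\,dt\le C\Big(\sup_J\sum_iW_i+K\Big)+Cr^{p-2}\int_J\sum_iW_i|\beta^i_t|^p\,dt .
\]
The right side is finite by Definition \ref{def:PS}, hence so is the left side. Lemma \ref{lem:drift} gives
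\begin{equation}\label{eq:betap}
|\beta^i_t|^p\le C+C\eta^{p-1}D^i_t(r).
\end{equation}
For small $\eta$ the last integral can therefore be absorbed, and
\[
\int_J\sum_iW_iD^i_t(r)\,dt\le Cr^{2-p}\Big(\sup_J\sum_iW_i+K\Big).
\]
Taking $W_i=1$ and $r=r_0$, and summing over the intervals, proves \eqref{eq:global}.

For the localized weights, \eqref{eq:mass1} gives $\sum_iW_i\le CNr^d$. Also $K\le CN\delta^d\le CNr^d$. Hence
\[
\frac1N\int_J\sum_iW_iD^i_t(r)\,dt\le Cr^{d+2-p},\qquad \frac1N\int_J\sum_iW_i\,dt\le Cr^{d+2}.
\]
The first inequality in \eqref{eq:hedberg} now gives the first bound in \eqref{eq:flux}. The second inequality and H\"older's inequality give the other one.

For general $r,x,J$, pass to the next larger scale of the grid and to a nearest centre, and cover $J$ by two grid intervals. This changes only the constant.
\end{proof}

We next control the sampling error and the Brownian noise. Let $\mathcal G$ be the set of points $(S,x)\in N^{-3}\mathbb Z^{1+d}$ with $\delta^2\le S\le T+3$ and $|x|\le3N^2$. For $t\le\tau$ with $t\le S-\delta^2$, put
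\[
M^{S,x}_t=-\frac{\sqrt2}N\sum_i\int_0^t\nabla\Phi_{S-s}(x-X^i_s)\cdot dB^i_s .
\]

\begin{lem}\label{lem:noise}
On an event $\Omega_2$ of probability at least $1-C'/N$,
\begin{equation}\label{eq:conf}
\max_i|X^i_0|\le N^2/2,\qquad\max_i\sup_{t\le T}|B^i_t|\le N,
\end{equation}
and, for all $(S,x)\in\mathcal G$ and all $t$ as above,
\begin{equation}\label{eq:noise}
|P_Sh_0(x)|+|M^{S,x}_t|\le CA^{-1/2}\Big(\frac{\delta^2}{S-t}\Big)^{d/4}.
\end{equation}
\end{lem}
\begin{proof}
The bounds \eqref{eq:conf} follow from Markov's inequality and Gaussian tails.

The variables $\Phi_S(x-X^i_0)$ are independent. Their size and their variance are both at most $CS^{-d/2}$. By Bernstein's inequality, outside an event of probability $2e^{-K}$,
\[
|P_Sh_0(x)|\le C\big(K/(NS^{d/2})\big)^{1/2}+CK/(NS^{d/2}).
\]
For $r=2^k\delta$, $k\ge0$, the bounds \eqref{eq:gauss} and \eqref{eq:mass1} show that the quadratic variation of $M^{S,x}$ up to time $\tau\wedge(S-r^2)$ is at most
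\[
\frac CN\int_{r^2}^\infty v^{-1-d/2}\,dv\le\frac C{Nr^d}.
\]
So, outside an event of probability $2e^{-K}$, we have $|M^{S,x}|\le C(K/(Nr^d))^{1/2}$ up to that time.

There are at most $CN^{5d+4}$ relevant triples $(S,x,r)$. Since $K/N=(5d+5)\delta^d/A$, a union bound gives \eqref{eq:noise}.
\end{proof}

\subsection{Convergence of the truncated system to \eqref{KS}}

In this subsection $a$ is any number in $[0,p-1)$; the value $a=0$ will be needed too. Write
\[
G(t)=\norm{g_t}_{-a},\qquad E^i_t=\beta^i_t-b_t(X^i_t).
\]

\begin{lem}\label{lem:error}
On $\{\tau>0\}$, for a.e.\ $t\le\tau$,
\[
|E^i_t|\le C\Big(I^i_t+\delta+\eps+\int_0^t(t-s)^{-(1+a)/2}G(s)\,ds\Big).
\]
\end{lem}
\begin{proof}
Replacing $\Gamma^0$ by $\Gamma^\eps$ in \eqref{eq:mild} changes $b_t$ by $(P_{\eps^2}-1)(b_t-b^0_t)$. This is $O(\eps)$ by Lemma \ref{lem:limit}. It remains to estimate
\[
\int_0^t\Big[\frac1N\sum_{j\ne i}\Gamma^\eps_u(X^i_t-X^j_{t-u})-\Gamma^\eps_u*\rho_{t-u}(X^i_t)\Big]du .
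\]
Split the integral at $u_0=2\theta\delta^2$.

For $u\le u_0$, the term with $\rho$ contributes at most $C\int_0^{u_0}u^{-1/2}du\le C\delta$. Among the particle terms, those with $\ell^{ij}\le\delta$ contribute at most $CI^i_t$. For $\varrho\ge\delta$, those with $\varrho<\ell^{ij}\le2\varrho$ contribute at most $C\varrho^{-d-1}u_0\varrho^d$, by \eqref{eq:mass1}. The sum over $\varrho=2^k\delta$ is at most $C\delta$.

For $u>u_0$, adding the term $j=i$ costs at most
\[
\frac CN\int_{u_0}^\infty u^{-(d+1)/2}\,du\le\frac{C\delta^{1-d}}N\le C\delta .
\]
The integrand then becomes
\[
\Gamma^\eps_u*h_{t-u}=\frac\chi\theta e^{-\lambda u/\theta}\,\nabla P_{u/\theta+\eps^2-\delta^2}\,g_{t-u},
\]
evaluated at $X^i_t$. Since $u/\theta-\delta^2\ge u/(2\theta)$, Lemma \ref{lem:heat} bounds it by $Cu^{-(1+a)/2}G(t-u)$.
\end{proof}

\begin{prop}\label{prop:conv}
There is $\gamma=\gamma(a,p)>0$ such that, almost surely on $\Omega_1\cap\Omega_2$,
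\begin{equation}\label{eq:conv}
\sup_{t\le\tau}\norm{g_t}_{-a}\le C(A^{-1/2}+\eta^\gamma)\,\delta^a+C'(\delta^{p-1}+\eps).
\end{equation}
\end{prop}
\begin{proof}
Fix $t\le\tau$ and $v\in(0,1]$. We bound $v^{a/2}|P_{v+\delta^2}h_t(x)|$ uniformly in $x$.

\emph{Step 1: reduction to the grid.} Suppose $|x|>2N^2$. All particles lie in $B(0,N^2)$; if $\tau=0$ this follows from \eqref{eq:conf}. The mass of $\rho_t$ outside this ball is at most $CN^{-2}$. Since $\delta^{-d}\le N$, we get $|P_{v+\delta^2}h_t(x)|\le C/N$.

For $S-t\ge\delta^2$, the function $(S,x)\mapsto P_{S-t}h_t(x)$ is Lipschitz with constant $C\delta^{-d-2}\le CN^2$. So, at a cost $C/N$, it suffices to estimate $P_{S-t}h_t(x)$ for $(S,x)\in\mathcal G$ with
\[
v\le v':=S-t-\delta^2\le2 .
\]
It\^o's formula and \eqref{eq:mild} give
\begin{multline}\label{eq:duhamel}
P_{S-t}h_t(x)=P_Sh_0(x)+M^{S,x}_t-\int_0^t\dv P_{S-s}(b_sh_s)(x)\,ds\\
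-\frac1N\sum_i\int_0^t\nabla\Phi_{S-s}(x-X^i_s)\cdot E^i_s\,ds .
\end{multline}
By \eqref{eq:noise} and $a<d/2$, the first two terms, multiplied by $v^{a/2}$, are at most $CA^{-1/2}\delta^a$. If $\tau=0$ there is nothing more to prove, so assume $\tau>0$.

\emph{Step 2: transport by the limit field.} Since $b_s$ is Lipschitz, \eqref{eq:gauss} and \eqref{eq:mass1} give the commutator estimate
\[
|P_{\delta^2}(b_sh_s)-b_sg_s|(x)\le C\int|x-y|\,\Phi_{\delta^2}(x-y)\,(\mu_s+\rho_s)(dy)\le C\delta .
\]
Write $P_{S-s}=P_{t-s}P_{v'}P_{\delta^2}$ and use Lemma \ref{lem:heat}. The third term of \eqref{eq:duhamel}, multiplied by $v^{a/2}$, is at most
\[
C\int_0^t(t-s)^{-1/2}\big(G(s)+\delta\big)\,ds .
\]

\emph{Step 3: the regular part of $E^i$.} By \eqref{eq:gauss} and \eqref{eq:mass1},
\[
\frac1N\sum_i|\nabla\Phi_{S-s}(x-X^i_s)|\le C(t-s)^{-1/2}.
\]
Insert Lemma \ref{lem:error} in the last term of \eqref{eq:duhamel}. By Fubini's theorem, the terms other than $I^i_s$ contribute at most
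\[
C(\delta+\eps)+C\int_0^t(t-s)^{-a/2}G(s)\,ds .
\]

\emph{Step 4: close encounters.} It remains to bound
\[
\mathcal S=\frac1N\sum_i\int_0^t|\nabla\Phi_{S-s}(x-X^i_s)|\,I^i_s\,ds .
\]
Let $r_k=2^k\sqrt{S-t}$ for $k\ge1$, and let $J_k$ be the set of $s\in[0,t]$ with $r_k^2/4\le S-s\le r_k^2$. These intervals cover $[0,t]$. We have $r_k\ge2^k\delta$ and $r_k^2\ge v$.

On $J_k$ the kernel is at most $Cr_k^{-d-1}w((X^i_s-x)/r_k)$. So \eqref{eq:flux} applies whenever $r_k\le r_0$. On the remaining intervals the kernel is bounded by $C'$, and \eqref{eq:hedberg} and \eqref{eq:global} bound their total contribution by $C'\delta^{p-1}$. Thus
\[
v^{a/2}\mathcal S\le C\sum_{k\ge1}r_k^a\min\big\{(\delta/r_k)^{p-1},\eta^{1-1/p}\big\}+C'\delta^{p-1}.
\]
Choose $a'\in(a,p-1)$. The minimum is at most $(\delta/r_k)^{a'}\eta^\gamma$, where
\[
\gamma=\Big(1-\frac1p\Big)\Big(1-\frac{a'}{p-1}\Big)>0 .
\]
The series is therefore at most $C\eta^\gamma\delta^a$.

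\emph{Step 5: conclusion.} Taking the supremum over $v$ and $x$, we have shown that
\[
G(t)\le C(A^{-1/2}+\eta^\gamma)\delta^a+C'(\delta^{p-1}+\eps)+C\int_0^t(t-s)^{-1/2}G(s)\,ds .
\]
The function $G$ is bounded by $C\delta^{-d}$, and the constant in front of the integral does not depend on $A$ or $\eta$. The singular Gronwall lemma gives \eqref{eq:conv}.
\end{proof}

\section{Scaling limit for the full system}\label{sec:full}

\subsection{Removal of the truncation}
We now fix the parameters, using the constants of Proposition \ref{prop:conv} for $a=0$. First choose $A$ large and $\eta$ small so that Proposition \ref{prop:apriori} applies and $C(A^{-1/2}+\eta^\gamma)\le1/4$. Put $C_*=A/\eta$. Then choose $\eps_0$ small and $N_0$ large so that $C'(\delta^{p-1}+\eps)\le1/4$ for $N\ge N_0$ and $\eps\le\eps_0$.

\begin{prop}\label{prop:removal}
If $N_0$ is large enough, then $\tau=\zeta\wedge T$ almost surely on $\Omega_1\cap\Omega_2$.
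\end{prop}
\begin{proof}
Proposition \ref{prop:conv} with $a=0$ gives
\[
\norm{\rho^N_\tau}_\infty\le\norm{P_{\delta^2}\rho_\tau}_\infty+\tfrac12\le R-\tfrac12 .
\]
By \eqref{eq:hedberg} and \eqref{eq:global}, $\int_0^\tau|\beta^i_t|\,dt\le C'N$ for every $i$. Together with \eqref{eq:conf}, this gives $|X^i_\tau|\le N^2/2+C'N<N^2$. Neither threshold is reached at time $\tau$, and the claim follows by continuity.
\end{proof}

\subsection{Existence for point sources}

\begin{prop}\label{prop:exist}
Let $d=2$, $\eps=0$ and $N\ge N_0$. There is a solution of class $p$ with $\PP(\zeta=T)\ge1-C'/N$.
\end{prop}
\begin{proof}
Keep $N$ fixed. Let $X^{k}=(X^{k,i})_i$ be the solution with $\eps=1/k\le\eps_0$, and let $\tau^k$ be its truncation time. Let $\zeta^k$ be the minimum of $\tau^k$ and the first time at which $\frac1N\sum_i\int_0^tD^i_s(r_0)\,ds$ exceeds the constant in \eqref{eq:global}. Propositions \ref{prop:apriori} and \ref{prop:removal} give $\PP(\zeta^k=T)\ge1-C'/N$.

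Recall that $\eps_*=0$. The definition of $\zeta^k$ and \eqref{eq:betap} give, almost surely and for $i\ne j$,
\begin{equation}\label{eq:unif}
\int_0^{\zeta^k}|\beta^{k,i}_t|^p\,dt+\int_0^{\zeta^k}\!\!\int_0^t\big(t-s+|X^{k,i}_t-X^{k,j}_s|^2\big)^{-(2+p)/2}\,ds\,dt\le C_N,
\end{equation}
with $C_N$ deterministic and independent of $k$. The first term gives a uniform H\"older bound on the integrated drifts. Hence the laws of $(X^k_{\cdot\wedge\zeta^k},B,\zeta^k)$ are tight. By Skorokhod's theorem we may assume that, along a subsequence, copies of these variables converge almost surely to a limit $(X,B,\zeta)$.

For each $k$, the increments of $B$ after time $t$ are independent of the history of $(X^k_{\cdot\wedge\zeta^k},B)$ up to time $t$ and of $\zeta^k\wedge t$. This property passes to the limit. So $B$ is a Brownian motion in the usual augmentation of the filtration generated by $(X_t,B_t,\zeta\wedge t)$, and $\zeta$ is a stopping time for it. The initial law is unchanged. Since $\{T\}$ is closed, $\PP(\zeta=T)\ge1-C'/N$.

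Almost surely, for $i\ne j$, the functions
\[
(s,t)\mapsto\Gamma^{1/k}_{t-s}(X^{k,i}_t-X^{k,j}_s)\,\one_{\{s<t<\zeta^k\}}
\]
converge almost everywhere to $\Gamma^0_{t-s}(X^i_t-X^j_s)\one_{\{s<t<\zeta\}}$. By \eqref{eq:kernel} and \eqref{eq:unif} they are bounded in $L^{(2+p)/3}([0,T]^2)$, and $(2+p)/3>1$. So they converge in $L^1$. The drifts therefore converge in $L^1(0,T)$, and the limit satisfies the equation of Definition \ref{def:PS}. Fatou's lemma and \eqref{eq:unif} give $\int_0^\zeta|\beta^i_t|^p\,dt<\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{teo:main}}
Part (ii) is Proposition \ref{prop:exist}. For part (i) we work on $\Omega_1\cap\Omega_2$, where $\tau=\zeta\wedge T$. The first bound in \eqref{eq:main1} was obtained in the proof of Proposition \ref{prop:removal}, whose argument applies at every $t\le\tau$. The second follows from \eqref{eq:betap} and \eqref{eq:global}.

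With $A$ and $\eta$ now fixed, apply Proposition \ref{prop:conv} with the exponent $a$ of the theorem. It gives
\begin{equation}\label{eq:final}
\sup_{t\le\tau}\norm{g_t}_{-a}\le C'e_N .
\end{equation}
Since $b$ is Lipschitz, Gronwall's lemma yields
\[
\sup_{t\le\tau}|X^i_t-\bar X^i_t|\le C\int_0^\tau|E^i_t|\,dt .
\]
Average over $i$ and use Lemma \ref{lem:error}. By \eqref{eq:hedberg} and \eqref{eq:global}, the terms $I^i$ contribute at most $C'\delta^{p-1}$. By \eqref{eq:final}, the other terms contribute at most $C'e_N$. This proves \eqref{eq:main2}.

Finally, for a test function $\varphi$,
\[
\langle h_t,\varphi\rangle=\langle h_t,\varphi-P_{\delta^2}\varphi\rangle+\langle P_1g_t,\varphi\rangle+\int_0^1\langle\nabla P_vg_t,\nabla\varphi\rangle\,dv .
\]
The first term is at most $C\delta\norm{\nabla\varphi}_\infty$. By Lemma \ref{lem:heat}, the other two are at most $C\norm{g_t}_{-a}\norm\varphi_{W^{1,1}}$. Now \eqref{eq:final} gives \eqref{eq:main3}. \qed

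\begin{proof}[Proof of Corollary \ref{cor:chaos}]
The first claim follows from \eqref{eq:main2} and the law of large numbers for the independent paths $\bar X^i$. If $\eps_N>0$, the pairs $(X^i,\bar X^i)$ are exchangeable. Then \eqref{eq:main2} implies $\mathbb E\big[1\wedge\sup_{t\le T}|X^i_t-\bar X^i_t|\big]\to0$ for each fixed $i$, which gives the second claim.
\end{proof}

\end{document}
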